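\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\QM{\mathbb Q}\def\RM{\mathbb R}\def\CM{\mathbb C}\def\ZM{\mathbb Z}
\def\AM{\mathbb A}\def\PM{\mathbb P}\def\FM{\mathbb F}
\def\SC{\mathcal S}\def\XC{\mathcal X}\def\NC{\mathcal N}
\def\RC{\mathcal R}\def\PC{\mathcal P}\def\VC{\mathcal V}
\def\gl{\mathfrak g}\def\mm{\mathfrak m}\def\ff{\mathbf f}\def\NN{\mathbf N}
\def\Tr{\mathrm{Tr}}\def\tr{\mathrm{tr}}\def\cusp{\mathrm{cusp}}\def\mun{^{-1}}

\title[Cuspidal cohomology and arithmetic 3-manifolds]
{Cuspidal cohomology and congruence covers of arithmetic hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

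\subsection{Main theorem}
Let $F$ be a number field, $D$ a quaternion algebra over $F$ and $H=SL(1,D)$.
Let $r_1$ be the number of real places where $D$ splits and $r_2$ the number of complex places.
We assume $r_1+r_2>0$, so that congruence subgroups of $H(F)$ define lattices in
$SL(2,\RM)^{r_1}\times SL(2,\CM)^{r_2}$. When $r_2>0$ this Lie group has no discrete series, and
limit multiplicity arguments produce no cohomology. We prove that cuspidal cohomology always exists.

\begin{theorem}\label{goal}
There is a cuspidal representation $\sigma$ of $H(\AM_F)$ such that $\sigma_\infty$ is tempered and has
non-zero relative Lie algebra cohomology, with trivial coefficients, in degree $r_1+r_2$.
Its contribution to $H^{r_1+r_2}_{\cusp}(\Gamma,\CM)$ has unbounded dimension as $\Gamma$ runs over
the congruence subgroups of $H(F)$.
\end{theorem}

Arithmetic hyperbolic $3$-manifolds correspond to $r_1=0$, $r_2=1$. The congruence covers of such a manifold
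are obtained by intersecting its fundamental group with the images of congruence subgroups of $H(F)$.

\begin{corollary}\label{betti}
Every arithmetic hyperbolic $3$-manifold has congruence covers with positive, and even arbitrarily large,
first Betti number.
\end{corollary}

The theorem settles, for all forms of $SL(2)$, the existence problem for cuspidal cohomology studied in
\cite{LS1} and \cite{BLS}. The corollary is the congruence form of the virtual Betti number conjecture.
Agol \cite{Ag} proved that closed hyperbolic $3$-manifolds have finite covers with positive first Betti number,
but his theorem does not provide congruence covers. To our knowledge these were available only in special cases.
Millson \cite{Mi} treated manifolds containing a totally geodesic surface.
Labesse and Schwermer \cite{LS1} treated fields $F$ reached from a totally real field by cyclic and cubic steps, and
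Rajan \cite{Ra} extended this to solvable extensions. Clozel \cite{Cl} allowed any $F$, under a condition on its
completions at the places where $D$ ramifies.

We follow the plan of \cite{LS1}: lift a modular form to $GL(2)$ over $F$, transfer it to $D^\times$ and restrict it to $H$.
The last step is provided by the theorem of Labesse and Schwermer on central morphisms \cite{LS2}.
The obstacle is the first step. It is known for totally real fields (see \cite{Di}, \cite{FLS}), for solvable
Galois extensions, and for some non-normal extensions of small degree (see \cite{Wa} for a recent case). We obtain what is needed for an arbitrary field.

\begin{theorem}\label{curve}
Given a finite set of primes, there is an elliptic curve over $\QM$, with multiplicative reduction at each of them,
which is modular over every number field.
\end{theorem}

Here modular means attached, at all places, to a cuspidal representation of $GL(2)$.

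\subsection{The method}
A modular form defines a Fourier series on $GL(2,\AM_E)$ for every number field $E$. One has to show that this series is
invariant under the Weyl element. We sum the defects of invariance over all algebras $E=\QM[T]/P$ with $P$ monic of degree $n$.
If the lifting is known in degrees less than $n$, this sum is invariant under the Fourier transform on $n\times n$ matrices.
The defect vanishes when all roots of $P$ are real, and the Fourier transform carries this information to every signature.

The orbital integrals we use are those of Jacquet and Rallis \cite{JR}, but twisted by a character of the id\`eles
which is not automorphic. Their partial Fourier transforms were studied by W.~Zhang \cite{Z1}.
The use of the Weil representation, and the induction on $n$ through the quadrics of \ref{slices},
are borrowed from the work of Zhang \cite{Z2} and Beuzart-Plessis \cite{BP} on fundamental lemmas.
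Freezing a vector at an auxiliary prime is a device from converse theorems \cite{CPS}.

\subsection{Organization of the paper}
Section \ref{local} expresses orbital integrals as Whittaker functions. Section \ref{arch} proves a density statement
at the real place. Two summation formulas are established in Section \ref{sum}. In Section \ref{appl} we deduce
the results stated above, and we end with algebras of degree $3$, $4$ and $5$.

\section{A variant of the Jacquet--Rallis integrals}\label{local}

\subsection{Notation}\label{notation}
Let $\AM$ be the ad\`ele ring of $\QM$ and $\psi$ the standard character of $\AM/\QM$. Additive measures are self-dual.
Multiplicative Haar measures give volume one to maximal compact subgroups at finite places.
Schwartz--Bruhat spaces are denoted by $\SC$. Archimedean representations are taken on their Fr\'echet spaces of smooth vectors.

Fix a finite set $S$ of places of $\QM$ containing $\infty$ and at least one prime. For each $v$ fix a quasi-character
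$\mu_v$ of $\QM_v^\times$, trivial on the maximal compact subgroup, such that
$$\mu_v\ \hbox{is unitary for $v\notin S$},\qquad \mu_v^2=|\cdot|_v\ \hbox{ for $v\in S$}.$$
We do not assume that $\prod\mu_v$ is trivial on $\QM^\times$.

Let $E$ be an \'etale $\QM_v$-algebra, with norm $N$ and trace $\Tr$. We denote by $I(E)$ the representation of $GL(2,E)$
obtained by normalized induction from $(\mu_v\circ N,\mu_v\mun\circ N)$, and by $\tau_E$ its generic irreducible constituent.
The center acts trivially. If $v\notin S$ then $\tau_E=I(E)$. If $v\in S$ is finite and $E$ is a field, $\tau_E$ is a twist of the
Steinberg representation. Finally $\tau_\RM$ is the discrete series of weight $2$ and $\tau_\CM$ is its base change.

For an \'etale $\QM$-algebra $E$ we put $E_v=E\otimes\QM_v$ and $\tau_E=\otimes_v\tau_{E_v}$. We say that $\tau_E$ is cuspidal
if it occurs in the cuspidal spectrum of $GL(2,\AM_E)$.
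In the rest of this section $v$ is fixed and omitted from the notation.

\subsection{Kirillov models}\label{kir}
Put $\psi_E=\psi\circ\Tr$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\Phi\in\SC(E^2)$ and $e\in E^\times$ let
\begin{align*}
W_\Phi(e)&=|Ne|^{1/2}\int_{E^\times}\Phi(y,e/y)\,\mu(N(y^2/e))\,d^\times y,\\
\Phi^\sharp(a,b)&=\int_{E^2}\Phi(a',b')\,\psi_E(ba'+b'a)\,da'\,db'.
\end{align*}
The functions $W_\Phi$ form the Kirillov model of $I(E)$ (see \cite[\S\S3, 5, 6]{JL}), which we identify with $I(E)$.
The map $\Phi\mapsto W_\Phi$ is continuous, and
$$\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)W(e)=\psi_E(xe)W(ye),\qquad wW_\Phi=W_{\Phi^\sharp}.$$

For $v\in S$ this can be made explicit. Let $\varepsilon=\mu|\cdot|^{-1/2}$, so that $\varepsilon^2=1$.
Write $\Phi(a,b)=\int\tilde\Phi(a,y)\psi_E(by)\,dy$ and let $\rho$ be the image of the measure $\tilde\Phi\,da\,dy$ under
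$(a,y)\mapsto y/a$. It is a smooth density on $\PM^1(E)$, and all smooth densities arise in this way. Up to a positive constant,
\begin{equation}\label{dens}
\varepsilon(Ne)W_\Phi(e)=\int_E\Phi(y,e/y)\,dy=\int_E\psi_E(ez)\,\rho(z).
\end{equation}
Thus $I(E)$ is the space of smooth densities on $\PM^1(E)$, with the natural action twisted by $\varepsilon\circ N\circ\det$.
The subspace $\tau_E$ consists of the densities with zero integral along each factor of $\PM^1(E)$.
Equivalently, $W_\Phi\in\tau_E$ if and only if the function \eqref{dens}, which is continuous on $E$, vanishes outside $E^\times$.

\subsection{Orbital integrals}
Let $G=G_n=GL(n)$ and let $\gl=\gl_n$ be its Lie algebra. Let $V$ and $V^*$ be the spaces of column and row vectors.
The group $G$ acts on $\XC_n=\gl\times V\times V^*$ by
$$g(X,a,b)=(gXg\mun,ga,bg\mun).$$
For $x=(X,a,b)$ put
$$\Delta^+(x)=\det(a,Xa,\dots,X^{n-1}a),\qquad\Delta^-(x)=\det(b;bX;\dots;bX^{n-1}).$$
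The product $\Delta=\Delta^+\Delta^-$ is invariant, and $x$ is called regular if $\Delta(x)\ne0$. We attach to $x$ the polynomials
$$P(T)=\det(T-X),\qquad Q(T)=P(T)\,b(T-X)\mun a .$$
A point with $\Delta^+\neq0$ has a unique translate for which $(a,Xa,\dots,X^{n-1}a)$ is the identity matrix.
So its stabilizer is trivial, and the orbits of such points correspond bijectively to the pairs $(P,Q)$, with $P$ monic of degree $n$ and
$\deg Q<n$. The regular orbits correspond to coprime pairs. By convention $\XC_0$ is a single regular point.

There are two commuting Fourier transforms on $\SC(\XC_n(\QM_v))$:
\begin{align*}
\hat f(X,a,b)&=\int f(Y,a,b)\,\psi(\tr\, XY)\,dY,\\
f^\sharp(X,a,b)&=\int f(X,a',b')\,\psi(ba'+b'a)\,da'\,db' .
\end{align*}
Both commute with $G$. For regular $x$ we define
$$\omega(x)=|\Delta(x)|^{1/2}\mu\big(\Delta^+(x)/\Delta^-(x)\big),\qquad O(f,x)=\int_Gf(gx)\,\omega(gx)\,dg .$$
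If $v\in S$ then $O(f,x)=\varepsilon(\Delta(x))\,O^+(f,x)$, where
$$O^+(f,x)=\int_Gf(gx)\,|\Delta^+(gx)|\,dg .$$
We shall consider $O^+$ on all orbits with $\Delta^+\ne0$, and write it $O^+(f,P,Q)$.

Let $E$ be \'etale of degree $n$. We identify $V$ with $E$ by a basis, and $V^*$ with $E$ by the trace form, so that $E\subset\gl$.
Let $\theta$ be a generator of the algebra $E$, with characteristic polynomial $P$.
The points $(\theta,1,e)$, $e\in E$, represent the orbits $(P,Q)$, and they are regular when $e\in E^\times$.
Put $\Phi^g(a,b)=\mu(\det g)^2\Phi(ga,bg\mun)$ and
$$W_{f,\theta}=\int_{G/E^\times}W_{f(g\theta g\mun,\cdot,\cdot)^g}\,dg .$$

\begin{lemma}\label{orb}
This integral converges in $I(E)$. It is continuous in $f$ and $\theta$, and locally constant in $\theta$ if $v$ is finite. One has
$$O(f,(\theta,1,e))=\omega(\theta,1,1)\,W_{f,\theta}(e),\qquad W_{f^\sharp,\theta}=wW_{f,\theta}.$$
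For $v\in S$ and $P$ squarefree, $O^+(f,P,Q)$ converges absolutely and is continuous in $(f,P,Q)$.
\end{lemma}

\begin{proof}
For finite $v$ the integrand is locally constant with compact support, locally uniformly in $\theta$.
Let $v=\infty$, and suppose that the distances between the eigenvalues of $\theta$ are bounded below. The spectral projectors of
$g\theta g\mun$ are then bounded by a power of its norm. Choosing unit eigenvectors, we find in each coset $gE^\times$ an element with
\begin{equation}\label{bound}
\|g\|+\|g\mun\|\le C(1+\|g\theta g\mun\|)^n .
\end{equation}
So each Schwartz seminorm of $f(g\theta g\mun,\cdot,\cdot)^g$ decreases rapidly on $G/E^\times$, which gives convergence and continuity.

The first identity follows from $\Delta^+(\theta,a,b)=N(a)\Delta^+(\theta,1,1)$ and
$\Delta^-(\theta,a,b)=N(b)\Delta^-(\theta,1,1)$. The second holds because $\sharp$ commutes with $G$.
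The last assertion follows from the same estimates and \eqref{dens}, since $(\theta,e)\mapsto(P,Q)$ is a local homeomorphism.
\end{proof}

\begin{definition}
A function $f$ is special if $W_{f,\theta}\in\tau_E$ for all $E$ and $\theta$.
\end{definition}

This is no condition if $v\notin S$. If $v\in S$, it means that $O^+(f,P,Q)=0$ whenever $P$ is squarefree and not prime to $Q$.

\begin{lemma}\label{onto}
Let $v$ be finite and let $\theta$ generate $E$. Every vector of $\tau_E$ is of the form $W_{f,\theta}$ with $f$ special.
\end{lemma}

\begin{proof}
Let $W_\Phi$ be the vector and let $K\subset G$ be a compact open subgroup fixing $\Phi$. Let $U\subset E$ be a compact open neighborhood of
$\theta$ consisting of pairwise non-conjugate generators. Let $\phi$ be the characteristic function of the compact open set
$\mathrm{Ad}(K)U$ and put $f=\phi\otimes\Phi$. For $\theta'\in U$ one has $\phi(g\theta'g\mun)\neq0$ exactly when $g\in KE^\times$.
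Hence $W_{f,\theta'}$ is a non-zero multiple of $W_\Phi$. The orbits with other characteristic polynomials do not meet the support of $f$.
\end{proof}

\subsection{Slices}\label{slices}
Let $(\epsilon_i)$ be the standard basis of $V$ and let $t\in\QM_v^\times$. The quadric $ba=t$ in $V\times V^*$ is the orbit of
$(\epsilon_n,t\epsilon_n^*)$, so it is $G_n/G_{n-1}$. Choose a measurable section $s$ of $G_n\to G_n/G_{n-1}$ such that $s$ and $s\mun$ are polynomially bounded
on the quadric. For instance, take as columns of $s$ an orthonormal basis of $\ker b$ followed by $a$.
At a finite place $p$, orthonormal means a basis of $\ker b\cap\ZM_p^n$. Put
$$f_t(X)=\int_{G_n/G_{n-1}}f\big(s(X,\epsilon_n,t\epsilon_n^*)\big)\,\mu(\det s)^2\,ds .$$
This function belongs to $\SC(\gl_n)$. Write
$$X=\begin{pmatrix}X'&a'\\b'&d\end{pmatrix},\qquad x'=(X',a',b')\in\XC_{n-1},\qquad f_{t,d}(x')=f_t(X).$$
For $x=(X,\epsilon_n,t\epsilon_n^*)$ one has $\Delta^+(x)=\pm\Delta^+(x')$ and $\Delta^-(x)=\pm t^n\Delta^-(x')$. Hence
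\begin{equation}\label{slice}
O(f,x)=\kappa(t)\,O(f_{t,d},x'),\qquad\kappa(t)=|t|^{n/2}\mu(t)^{-n}.
\end{equation}
Likewise $O^+(f,x)=O^+(f_{t,d},x')$ when the left side converges absolutely. The invariants of $x$ and $x'$ are related by
$$Q=tP',\qquad P=(T-d)P'-Q'.$$
The map $f\mapsto f_t$ commutes with the Fourier transform in $X$. Writing the trace form in blocks we get
\begin{equation}\label{fourier}
(\hat f)_{t,d}=\int\big((f_{t,d'})^\sharp\big)^{\wedge}\,\psi(dd')\,dd' .
\end{equation}

\begin{proposition}\label{stable}
If $f$ is special, so are $f^\sharp$, $f_{t,d}$ and $\hat f$.
\end{proposition}

\begin{proof}
We may assume $v\in S$. The assertion for $f^\sharp$ follows from Lemma \ref{orb}.
Put $f^0(X)=\int f(X,a,0)\,da$. For $P$ squarefree, $O^+(f,P,0)$ is a non-zero multiple of the ordinary orbital integral of $f^0$ attached to $P$.
We claim that $f$ is special if and only if all $f_{t,d}$ are special and the regular semisimple orbital integrals of $f^0$ vanish.

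Consider pairs $(P,Q)=(RP_1,RQ_1)$ with $R$ monic and non-constant. The first condition concerns those with $P$ squarefree.
The condition on slices concerns those with $Q$ squarefree of degree $n-1$. For pairs of both kinds, the two integrals agree.
A pair of the second kind is a limit of pairs of both kinds with the same $t$, obtained by perturbing $P_1$.
A pair of the first kind with $Q\ne0$ is a limit of pairs of both kinds, obtained by perturbing $Q_1$.
The claim now follows from the continuity in Lemma \ref{orb}.

It remains to treat $\hat f$, which we do by induction on $n$. By \eqref{fourier}, all $(\hat f)_{t,d}$ are special.
Moreover $(\hat f)^0$ is the Fourier transform of $f^0$. By Harish-Chandra (\cite{HC}, \cite{Va}),
the Fourier transform of a regular semisimple orbital integral is given by an invariant, locally integrable, tempered function.
By Weyl's integration formula, the regular semisimple orbital integrals of $(\hat f)^0$ therefore vanish.
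\end{proof}

\subsection{An auxiliary test function}
The next function will remove the singular terms from the summation formulas.

\begin{lemma}\label{aux}
Let $q\notin S$ be a prime. There are functions $\ff_n=\phi_n\otimes\Phi_n$ in $\SC(\XC_n(\QM_q))$, with $\ff_0=1$, such that for $n\ge1$:
\begin{enumerate}
\item $\phi_n$ and $\hat\phi_n$ are supported on matrices with $n$ distinct eigenvalues in $\QM_q$;
\item $\Phi_n$ and $\Phi_n^\sharp$ are supported on $ba\ne0$;
\item for suitable sections, all $(\ff_n)_{t,d}$ and $(\ff_n^\sharp)_{t,d}$ are multiples of $\ff_{n-1}$;
\item $O(\ff_n,\cdot)$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\phi_n(X)=\ff_{n-1}(x')\chi(d)$, where $\chi(d)=\psi(cd)\mathbf 1_{c+\ZM_q}(d)$ and $|c|$ is large.
On the supports of $\phi_n$ and $\hat\phi_n$ we have $|d|=|c|$, while $(P',Q')$ stays in a fixed compact set with $P'$ split and squarefree.
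By Hensel's lemma, $P=(T-d)P'-Q'$ has a root near each root of $P'$ and one large root. This gives (1).

Choose $R\in\QM_q$ with $|R|>1$ so large that $K_R=1+R\mun M_n(\ZM_q)$ fixes $\phi_n$ under conjugation. Consider the boxes
$$B_\pm=(\pm R\epsilon_n+\ZM_q^n)\times(\pm R\epsilon_n^*+\ZM_q^n)$$
and put $\Phi_n=\psi(ba)\mathbf 1_{B_+}$. On $B_+$ one has $\psi(ba)=\psi(Ra_n+Rb_n-R^2)$, whence $\Phi_n^\sharp=\psi(-ba)\mathbf 1_{B_-}$.
As $|ba|=|R|^2$ on both boxes, (2) holds.

Let $(a,b)\in B_\pm$ with $ba=t$. Put $\alpha=\pm a/R$ and $\beta=\pm Rb/t$. The matrix $k$ with columns
$\epsilon_i-(\beta\epsilon_i)\alpha$ for $i<n$, followed by $\alpha$, lies in $K_R$. We can take $s=\pm Rk$ at this point.
Then $(\ff_n)_t$ and $(\ff_n^\sharp)_t$ are multiples of $\phi_n$, which gives (3).
For $\ff_n$ and $t=R^2$ the multiple is non-zero, being the integral of a non-zero constant over a non-empty open set. So (4) follows from \eqref{slice} by induction.
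\end{proof}

\section{The real place}\label{arch}

\subsection{A density statement}
In this section $v=\infty$ and $E=\RM^{n-2r}\times\CM^r$ with $r\ge1$. We use a basis adapted to this decomposition;
a change of basis only translates test functions by $G(\RM)$.

\begin{definition}
A function $f\in\SC(\XC_n(\RM))$ is of real type if $\hat f(X,a,b)=0$ whenever $X$ has a non-real eigenvalue.
We denote by $\NC\subset\tau_E$ the closed span of the vectors $\mathrm{diag}(y,1)W_{f,\theta}$, where
$y\in E^\times$, $\theta$ generates $E$, and $f$ is special and of real type.
\end{definition}

The operator $\partial\bar\partial$ sends functions on $\PM^1(\CM)$ to densities of integral zero. Applying it in each variable gives a continuous equivariant map
$$\iota:C^\infty(\PM^1(\CM)^r)\to\tau_{\CM^r}.$$

\begin{proposition}\label{dense}
The space $\NC$ contains $W\otimes\iota(h)$ for all $W\in\tau_{\RM^{n-2r}}$ and all $h\in C_c^\infty((\CM^\times)^r)$.
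\end{proposition}

The proof occupies this section. Let $\NN$ be the operator of multiplication by $Ne$. It comes from the enveloping algebra
of the upper unipotent subgroup, and by \ref{kir} it maps $I(E)$ continuously into $\tau_E$.

\begin{lemma}\label{lie}
The space $\NC$ is stable under the Lie algebra $\mathfrak{sl}(2,E)$. It contains $\NN W_{f,\theta}$ for every $f$ of real type, special or not.
\end{lemma}

\begin{proof}
Multiplication of $f$ by a polynomial acts on $\hat f$ as a differential operator, so it preserves the real type. So does $\sharp$.
Multiplication by $bX^ja$ preserves special functions and multiplies $W_{f,\theta}(e)$ by $\Tr(\theta^je)$.
Hence, for fixed $\theta$, the space of the $W_{f,\theta}$ with $f$ special and of real type is stable under $w$ and the upper nilpotent subalgebra.
It is therefore stable under $\mathfrak{sl}(2,E)$, and so is $\NC$.
For any $f$ the function $\Delta f$ is special, and $W_{\Delta f,\theta}$ is a non-zero multiple of $\NN W_{f,\theta}$.
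\end{proof}

\subsection{The case $n=2$}
Let $\RC_\CM\subset I(\CM)$ be the closed span of the $W_{f,i}$, where $f\in\SC(\XC_2(\RM))$ and $\hat f$ vanishes for $X$ outside
some compact set of matrices with distinct real eigenvalues. By the argument just given, $\RC_\CM$ is stable under $w$ and $\mathfrak{sl}(2,\CM)$.

\begin{lemma}\label{two}
For $c,\beta\in C_c^\infty(\RM^\times)$, the function $e\mapsto c(\Tr\,e)\,\hat\beta(\Tr\,ie)$ lies in $\RC_\CM$.
\end{lemma}

\begin{proof}
Choose $\phi\ge0$ in $\SC(\gl_2)$ with $\phi(0)>0$ and $\hat\phi$ compactly supported.
Choose $\Phi\geq0$ in $C_c^\infty(V\times V^*)$ with $\Phi(\epsilon_2,t\epsilon_2^*)>0$ for $t$ in the support of $c$. For $0<\delta\le1$ put
$$f_\delta(X,a,b)=\delta\,\phi(\delta X)\,\Phi(a,b)\,c(ba)\,\hat\beta(bXa).$$
In the variable $X$, the support of $\hat f_\delta$ lies within $O(\delta)$ of a compact set of rank one matrices $-y\,ab$ with $y\ne0$ and $ba\ne0$.
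These have the distinct real eigenvalues $0$ and $-y\,ba$. So $W_{f_\delta,i}\in\RC_\CM$ for small $\delta$.

We compute this vector by \eqref{slice}. The orbit of $(i,1,e)$ has $P=T^2+1$, $t=\Tr\,e$ and $td=\Tr\,ie$.
Use a smooth section $s=s(a,b)\in SL(2,\RM)$ over the quadric $ba=1$. Up to a positive constant,
$W_{f_\delta,i}(e)=c(t)\hat\beta(td)\gamma_\delta(t,d)$, where
$$\gamma_\delta(t,d)=\int_{ba=1}\Phi(a,tb)\int_\RM
\phi\left(s\begin{pmatrix}-\delta d&y\\-\delta^2(1+d^2)/y&\delta d\end{pmatrix}s\mun\right)dy\,ds .$$
For $t$ in the support of $c$, the element $s$ stays in a compact set. On the matrix entries $X_{jk}$, the derivative $\partial_d$ acts as
$$\delta(\partial_{22}-\partial_{11})+\frac{2d}{1+d^2}X_{21}\partial_{21}.$$
Hence all derivatives of $\gamma_\delta$ in $(t,d)$ are bounded uniformly in $\delta$. As $\delta\to0$, the function $\gamma_\delta$ tends pointwise to a smooth function $\gamma(t)$,
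positive on the support of $c$. So $W_{f_\delta,i}$ is bounded in $\SC(\CM)$ and converges pointwise. It therefore converges in $\SC(\CM)$, which embeds
continuously in $I(\CM)$ by \eqref{dens}. The limit is $\gamma(t)c(t)\hat\beta(td)$, and it remains to replace $c$ by $c/\gamma$.
\end{proof}

Let $\PC\subset\SC(\CM)\subset C^\infty(\PM^1(\CM))$ be the set of functions
$$h(x+iy)=\hat c(x)\beta(y),\qquad c,\beta\in C_c^\infty(\RM^\times).$$
By \eqref{dens}, the lemma says that $\RC_\CM$ contains the densities $h\,dx\,dy$ for $h\in\PC$. On these, $\NN$ acts as a multiple of the Laplacian. Thus
\begin{equation}\label{iota}
\iota(\PC)\subset\NN\RC_\CM .
\end{equation}

\begin{lemma}\label{poly}
The closed span in $C^\infty(\PM^1(\CM))$ of the translates of $\PC$ and $w\PC$ under the maps $z\mapsto yz$, $y\in\CM^\times$, contains $C_c^\infty(\CM^\times)$.
\end{lemma}

\begin{proof}
Let $u$ be a distribution annihilating this span. For $\beta\in C_c^\infty(\RM^\times)$, the tempered distribution $\int u(x+iy)\beta(y)\,dy$ has Fourier transform
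supported at $0$. So it is a polynomial in $x$, of degree less than an integer $m$ independent of $\beta$. Hence $\partial_x^mu=0$ outside the real axis.

The same holds for every line through $0$ and the derivative along it. Near a point of $\CM^\times$ we can use two different lines, so $u$ is locally a polynomial.
Thus $u=p(z,\bar z)\,dx\,dy$ on $\CM^\times$ for a polynomial $p$. Applying this to $wu$, we see that $|z|^{-4}p(-1/z,-1/\bar z)$ is also a polynomial.
It tends to $0$ at infinity, so $p=0$. We conclude by the Hahn--Banach theorem.
\end{proof}

\subsection{Descent to a Levi subgroup}
Let $\RC=I(\RM)^{\otimes(n-2r)}\otimes\RC_\CM^{\otimes r}\subset I(E)$.

\begin{lemma}\label{descent}
One has $\NN\RC\subset\NC$.
\end{lemma}

\begin{proof}
Let $\ell$ be a continuous linear form on $\tau_E$ vanishing on $\NC$, and put $L(\Phi)=\ell(\NN W_\Phi)$. This is a tempered distribution.
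We must show that $\ell$ vanishes on $\NN\RC$.

Let $M=GL(1,\RM)^{n-2r}\times GL(2,\RM)^r\supset E^\times$, with Lie algebra $\mm$. Write $X=X_\mm+X_\perp$ according to $\gl=\mm\oplus\mm^\perp$.
Let $\theta_0=(0,\dots,0,i,\dots,i)\in E$. Let $f^M\in\SC(\mm\times V\times V^*)$ be a product of one function for each block.
In a block of size two we take a function as in the definition of $\RC_\CM$. In a block of size one we take $\phi\otimes\Phi$,
with $\Phi$ arbitrary, $\phi(0)=1$ and $\hat\phi$ compactly supported. It suffices to prove that
\begin{equation}\label{levi}
\int_{M/E^\times}L\big(f^M(m\theta_0m\mun,\cdot,\cdot)^m\big)\,dm=0 .
\end{equation}

Multiplying each factor of $f^M$ by a character of the trace of its block does not change \eqref{levi}. So we may assume that $\hat f^M$ is supported over a compact set of
matrices with $n$ distinct real eigenvalues. Put $f(X,a,b)=f^M(X_\mm,a,b)\chi(X_\perp)$, where $\int\chi=1$ and $\hat\chi$ is supported near $0$.
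Then $f$ is of real type. Let $Z\in E$ be central in $\mm$, with centralizer $M$. For $\lambda>0$, the function $f^\lambda(X,a,b)=f(X-\lambda Z,a,b)$ is of real type as well.

Let $\alpha\in C_c^\infty(E)$ be supported near $\theta_0$. For large $\lambda$, the elements $\theta+\lambda Z$ with $\theta$ in the support of $\alpha$ are pairwise
non-conjugate generators of $E$. Define
$$\Psi_\lambda(X)=\alpha(\theta)L\big(f(X,\cdot,\cdot)^g\big)\quad\hbox{if}\quad X+\lambda Z=g(\theta+\lambda Z)g\mun$$
for such a $\theta$, and $\Psi_\lambda(X)=0$ otherwise. By Lemma \ref{lie}, $\ell(\NN W_{f^\lambda,\theta+\lambda Z})=0$.
Weyl's integration formula then gives $\int_\gl\Psi_\lambda(X)\,dX=0$.

We let $\lambda\to\infty$. By the inverse function theorem at $Z$, there is $c>0$ such that for $\|X\|\le c\lambda$ we can write
$$X+\lambda Z=k(X^\lambda+\lambda Z)k\mun,\qquad X^\lambda\in\mm,$$
with $k=1+O(\|X\|/\lambda)$ and $X^\lambda=X_\mm+O(\|X\|^2/\lambda)$.
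If $c$ is small, the eigenvalues of different blocks remain separated. The condition defining $\Psi_\lambda$ then reads $X^\lambda=m\theta m\mun$ with $m\in M$, and $g=km$.
So $\Psi_\lambda(X)$ tends to $\alpha(\theta)L(f(X,\cdot,\cdot)^m)$ if $X_\mm=m\theta m\mun$ with $\theta$ in the support of $\alpha$, and to $0$ otherwise.

Moreover $g$ and $g\mun$ can be taken bounded by a fixed power of $2+\|X\|$, uniformly in $\lambda$. For $\|X\|\le c\lambda$ this is \eqref{bound} for the blocks of $M$.
For $\|X\|>c\lambda$ it is \eqref{bound} for $G$, since then $\|X+\lambda Z\|=O(\|X\|)$. As $L$ is tempered and $f$ is a Schwartz function, dominated convergence applies.
We integrate the limit over $\mm^\perp$ and use Weyl's formula on $\mm$. Since $\alpha$ is arbitrary, we obtain \eqref{levi}.
\end{proof}

\subsection{Proof of Proposition \ref{dense}}
Both $\RC$ and $\NC$ are stable under $\mathfrak{sl}(2,E)$. So the elements $\xi$ of the enveloping algebra with $\xi\RC\subset\NC$ form a two-sided ideal.
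This ideal contains $\NN$, and it is stable under the adjoint action of the connected group $SL(2,E)$.
Let $w'\in SL(2,E)$ have component $1$ or $w$ at each factor. Since $w'\RC=\RC$, we get
$$w'\NN\RC=(\mathrm{Ad}(w')\NN)\RC\subset\NC .$$
Now use \eqref{iota}, the stability of $\NC$ under the diagonal torus, and Lemma \ref{poly} at each complex factor. We find that $W\otimes\iota(h)\in\NC$ for
$h\in C_c^\infty((\CM^\times)^r)$ and $W\in(\NN I(\RM))^{\otimes(n-2r)}$. This last space contains a non-zero vector which is finite under the maximal compact subgroup.
Under the Lie algebra and the diagonal torus, such a vector generates a dense subspace of the irreducible representation $\tau_{\RM^{n-2r}}$. \qed

\section{Two summation formulas}\label{sum}

\subsection{A global distribution}
For $f\in\SC(\XC_n(\AM))$ put
$$J(f)=\sum_x\int_{G(\AM)}f(gx)\prod_v\omega_v(g_vx)\,dg,$$
where $x$ runs over the regular $G(\QM)$-orbits in $\XC_n(\QM)$. Let $J_P(f)$ be the contribution of the orbits with characteristic polynomial $P$.

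\begin{lemma}\label{conv}
The expression $J(f)$ converges absolutely and is a tempered distribution.
\end{lemma}

\begin{proof}
Choose $x$ with $(a,Xa,\dots,X^{n-1}a)=1$. The entries of $g$ are then polynomials in $gx$, and $\det g\cdot\Delta^-(gx)=\Delta(x)$.
If $f(gx)\ne0$, the coefficients of $(P,Q)$ lie in a fixed lattice, so $|\Delta(x)|_\infty$ is bounded below.
The finite part of $g$ has bounded denominators, and its determinant divides a fixed multiple of $\Delta(x)$.
It thus lies in a set whose volume is polynomially bounded in $|\Delta(x)|_\infty$, and the finite part of the weight is bounded.
At infinity, $g$, $g\mun$, $(P,Q)$ and the weight are all bounded by powers of $2+\|g_\infty x\|$. So the terms decrease rapidly in $(P,Q)$,
with bounds given by Schwartz seminorms.
\end{proof}

A product $f=\otimes f_v$ is called special if all $f_v$ are special.

\subsection{The transform $\sharp$}
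For an \'etale $\QM$-algebra $E$ and $W\in\tau_E$ put
$$\Theta(W)=\sum_{e\in E^\times}W(e).$$
This Fourier series converges absolutely and is continuous in the archimedean component of $W$. It is invariant under the group $B(E)$ of upper triangular matrices.
If $\tau_E$ is cuspidal, $\Theta(W)$ is the value at $1$ of the cusp form attached to $W$, and so $\Theta(wW)=\Theta(W)$.

Let $P\in\QM[T]$ be squarefree, let $E=\QM[T]/P$ and let $\theta$ be the class of $T$. For $f=\otimes f_v$ put $W_{f,\theta}=\otimes_vW_{f_v,\theta}$.
Almost all factors are the normalized spherical vector, because for almost all $p$ the matrix $g\theta g\mun$ is integral only if $g\in G(\ZM_p)E_p^\times$.
If $f$ is special, Lemma \ref{orb} gives
\begin{equation}\label{fiber}
J_P(f)=c_\theta\,\Theta(W_{f,\theta}),\qquad J_P(f^\sharp)=c_\theta\,\Theta(wW_{f,\theta}),
\end{equation}
where $c_\theta=\prod_v\omega_v(\theta,1,1)\neq0$. This proves:

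\begin{proposition}\label{voronoi}
If $f$ is special, $P$ is squarefree and $\tau_{\QM[T]/P}$ is cuspidal, then $J_P(f^\sharp)=J_P(f)$.
\end{proposition}

\subsection{The Fourier transform on matrices}

\begin{proposition}\label{poisson}
Assume that $\tau_E$ is cuspidal for all fields $E$ of degree less than $n$. Let $f=\otimes f_v\in\SC(\XC_n(\AM))$ be special,
with $f_q$ a multiple of $\ff_n$ or of $\ff_n^\sharp$ for some $q\notin S$. Then $J(\hat f)=J(f)$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. By Lemma \ref{aux}(2), only orbits with $t=ba\ne0$ contribute to $J(f)$ or $J(\hat f)$.
We form slices at all places, using at $q$ the sections of Lemma \ref{aux}. For given $t\in\QM^\times$, almost all $(f_p)_t$ are the characteristic function of $\gl(\ZM_p)$.
By \eqref{slice},
$$J(f)=\sum_{t\in\QM^\times}\Big(\prod_v\kappa_v(t)\Big)\sum_{d\in\QM}J(f_{t,d}),$$
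and similarly for $\hat f$. Each $f_{t,d}$ is special by Proposition \ref{stable}, and its component at $q$ is a multiple of $\ff_{n-1}$.
By Lemma \ref{aux}(1), only squarefree polynomials of degree $n-1$ contribute to $J(f_{t,d})$ and $J((f_{t,d})^\sharp)$.
Proposition \ref{voronoi} and the induction hypothesis give
$$J(f_{t,d})=J\big((f_{t,d})^\sharp\big)=J\big(((f_{t,d})^\sharp)^\wedge\big).$$
By Lemma \ref{conv}, the last expression is the value at $d$ of a function in $\SC(\AM)$. By \eqref{fourier}, its Fourier transform is $d\mapsto J((\hat f)_{t,d})$.
Poisson summation in $d$ ends the proof.
\end{proof}

\subsection{A consequence}

\begin{proposition}\label{weyl}
Assume that $\tau_E$ is cuspidal for all totally real fields and for all fields of degree less than $n$. Let $E$ be a field of degree $n$ with a complex place,
and let $q\notin S$ split completely in $E$. There is a non-zero $W_q\in\tau_{E_q}$ such that
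$$\Theta(wW)=\Theta(W)\qquad\hbox{for}\quad W=W_\infty\otimes W_q\otimes W',$$
whenever $W_\infty\in\NC$ and $W'\in\otimes_{p\ne q}\tau_{E_p}$.
\end{proposition}

\begin{proof}
Let $f=\otimes f_v$ be special, with $f_q=\ff_n$ and $f_\infty$ of real type. Proposition \ref{poisson}, applied to $f$ and $f^\sharp$, gives
$$J(f)-J(f^\sharp)=J(\hat f)-J(\hat f^\sharp).$$
On the right only squarefree polynomials with real roots contribute, and $\hat f$ is special. So the right side vanishes by Proposition \ref{voronoi}.

Fix a monic $P\in\QM[T]$ of degree $n$ and a prime $p\notin S\cup\{q\}$. We may multiply $f_p$ by the characteristic function of the set of $X$ whose
characteristic polynomial is congruent to $P$ modulo $p^j$. This operation commutes with $\sharp$ and preserves our hypotheses. Letting $j\to\infty$ and using Lemma \ref{conv}, we get
$$J_P(f)=J_P(f^\sharp)\qquad\hbox{for every $P$.}$$

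By Lemma \ref{aux}(1), (4) and Lemma \ref{orb}, there is a non-empty open set $U$ of generators of $E_q\simeq\QM_q^n$ on which $W_{\ff_n,\theta}$ is a fixed
non-zero vector $W_q$. Every $\theta\in E\cap U$ generates $E$. By \eqref{fiber} and Lemma \ref{onto}, the required identity holds for $W_\infty=W_{f_\infty,\theta}$ and all $W'$.

The vectors $W_\infty$ for which it holds for all $W'$ form a closed subspace. As $E\cap U$ is dense in $E_\infty$, this subspace contains $W_{f_\infty,\theta}$ for every
generator $\theta$ of $E_\infty$. Both $\Theta$ and $\Theta\circ w$ are invariant under $\mathrm{diag}(y,1)$ for $y\in E^\times$. So the subspace is stable under those
$y$ which fix $W_q$, and these are dense in $E_\infty^\times$. It therefore contains $\NC$.
\end{proof}

\section{Application to cuspidal representations}\label{appl}

\subsection{Construction of automorphic forms}

\begin{theorem}\label{lift}
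Let $(\mu_v)$ be as in \ref{notation}. If $\tau_E$ is cuspidal for every totally real field $E$, it is cuspidal for every number field $E$.
\end{theorem}

\begin{proof}
We use induction on $n=[E:\QM]$, and we may assume that $E$ has $r\ge1$ complex places. Take $q$ and $W_q$ as in Proposition \ref{weyl}.
Let $K\subset GL(2,E_q)$ be a proper principal congruence subgroup fixing $W_q$, and put $\Gamma=GL(2,E)\cap K$.
If $\bar B$ is the lower triangular group, Gauss decomposition gives
\begin{equation}\label{gauss}
\Gamma=(\Gamma\cap B(E))(\Gamma\cap\bar B(E)).
\end{equation}
Let $Y=\PM^1(\CM)^r$. Let $\VC$ be the product of the components of $\tau_E$ at the real places and at the finite places not above $q$. The group
$GL(2,\AM_E^q)$, and hence $\Gamma$, acts on $C^\infty(Y)\otimes\VC$. We regard
$$\Theta_\infty(h\otimes W')=\Theta(\iota(h)\otimes W_q\otimes W'),\qquad
\Theta_0(h\otimes W')=\Theta\big(w(\iota(h)\otimes W_q\otimes W')\big)$$
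as distributions on $Y$ depending linearly on $W'\in\VC$.

They are invariant under the stabilizers in $\Gamma$ of the points $\infty$ and $0$ of $\PM^1(E)$ respectively.
So we can define $\Theta_{\gamma\infty}=\gamma\Theta_\infty$ and $\Theta_{\gamma0}=\gamma\Theta_0$ for $\gamma\in\Gamma$.
For $x\in\PM^1(E)$, let $U_x\subset Y$ be the set of points which differ from $x$ in every coordinate.
By Propositions \ref{weyl} and \ref{dense}, $\Theta_\infty=\Theta_0$ on $U_\infty\cap U_0$.
By \eqref{gauss}, $\Gamma$ is transitive on $\Gamma\infty\times\Gamma0$. Hence
$$\Theta_x=\Theta_y\quad\hbox{on}\quad U_x\cap U_y\qquad(x\in\Gamma\infty,\ y\in\Gamma0).$$
A point of $Y$ lies outside $U_x$ for at most $r$ values of $x$. So the $U_x$ with $x\in\Gamma\infty$ cover $Y$, and so do the $U_y$ with $y\in\Gamma0$.
It follows that the restrictions $\Theta_x|_{U_x}$, $x\in\Gamma\infty$, agree on overlaps. They glue to a $\Gamma$-invariant linear form $\Lambda$ on $C^\infty(Y)\otimes\VC$.
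A finite partition of unity shows that $\Lambda$ is continuous in the archimedean variables.

The form $\Lambda$ is not zero. Indeed it equals $\Theta_\infty$ on $C_c^\infty(\CM^r)\otimes\VC$, a space stable under the upper unipotent group over $\AM_E^q$.
If $\Theta_\infty$ vanished there, so would each term of its Fourier series. But $W_q(e)\ne0$ for some $e\in E^\times$, and we can choose $\iota(h)$ and $W'$ non-zero at $e$.

By weak approximation $GL(2,\AM_E)=GL(2,E)\,K\,GL(2,\AM_E^q)$. For $\xi\in C^\infty(Y)\otimes\VC$, the formula
$$\varphi_\xi(\gamma kg)=\Lambda(g\xi)$$
thus defines a function on $GL(2,E)\backslash GL(2,\AM_E)$. It has moderate growth, since $\Lambda$ is continuous and the archimedean representation has moderate growth.
So it is an automorphic form when $\xi$ is finite under the maximal compact subgroup. Let $\Pi$ be an irreducible quotient of the module generated by a non-zero such form.
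Away from $q$ and the complex places, $\Pi$ agrees with $\tau_E$. At a complex place it is a constituent of $C^\infty(\PM^1(\CM))$, so it is trivial or equal to $\tau_\CM$.

If $\Pi$ were not cuspidal, it would be a constituent of a representation induced from two id\`ele class quasi-characters \cite{La}.
Their ratio would have absolute value $|\cdot|^s$ for a real $s$. The places outside $S$ give $s=0$ and the finite places above $S$ give $s=\pm1$, which is absurd.
So $\Pi$ is cuspidal, hence generic, and it agrees with $\tau_E$ away from $q$. We repeat the argument with another prime $q$. Strong multiplicity one then gives $\Pi\simeq\tau_E$.
\end{proof}

\subsection{Proof of Theorem \ref{curve}}
We use the following result \cite[Theorem 3]{FLS}. An elliptic curve over a totally real field $E$ is modular if the absolute Galois group of
$E(\zeta_5)$ acts absolutely irreducibly on its $5$-torsion.

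Let $M>1$ be divisible by the given primes. For a non-zero integer $m$ consider
$$A_m:\quad y^2+xy=x^3+Mm .$$
Here $c_4=1$ and the discriminant is $-Mm(1+432Mm)$. So $A_m$ is semistable, with multiplicative reduction at the primes dividing $M$.
The $j$-invariant has degree two in $m$. Hence the projective monodromy of the $5$-torsion over $\overline\QM(m)$ has index at most two in the simple group $PSL(2,\FM_5)$.
The monodromy is therefore $SL(2,\FM_5)$. By Hilbert's irreducibility theorem we can choose $m$ so that the image of Galois acting on $A_m[5]$ contains $SL(2,\FM_5)$.

Let $E$ be totally real. Its absolute Galois group contains every complex conjugation. Their images are non-scalar and generate a subgroup normalized by $SL(2,\FM_5)$,
which must contain $SL(2,\FM_5)$. This perfect group is still contained in the image over $E(\zeta_5)$. So $A_m$ is modular over $E$.

Let $S$ consist of $\infty$ and the primes of bad reduction. The cuspidal representation of $GL(2,\AM)$ attached to $A_m$ is $\tau_\QM$ for a family $(\mu_v)$ as in \ref{notation};
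unitarity outside $S$ is Hasse's bound. For any number field $E$, the local representations attached to $A_m$ over $E$ are the components of $\tau_E$.
By local-global compatibility (\cite{Ca}, \cite{Ta}), $\tau_E$ is cuspidal for $E$ totally real. Theorem \ref{lift} now applies. \qed

\subsection{Proof of Theorem \ref{goal} and Corollary \ref{betti}}
Apply Theorem \ref{curve} to the primes below the finite places where $D$ ramifies. The cuspidal representation $\tau_F$ is square integrable modulo the center at all
places where $D$ ramifies. By \cite[\S16]{JL} it transfers to a cuspidal representation $\pi$ of $D^\times(\AM_F)$. The component of $\pi$ is trivial at the ramified real places,
$\tau_\RM$ at the other real places, and $\tau_\CM$ at the complex places.

By \cite[Theorem 1.1.1]{LS2}, the restriction of a cuspidal representation along a morphism inducing a central isogeny of derived groups contains a cuspidal representation.
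Let $\sigma$ be such a constituent of $\pi|_{H(\AM_F)}$. At a split real place, $\sigma$ is one of the two discrete series of weight $2$ of $SL(2,\RM)$.
At a complex place it is the restriction of $\tau_\CM$, which is irreducible. These representations are tempered and have non-zero cohomology in degree one.
By the K\"unneth formula, $\sigma_\infty$ has non-zero cohomology in degree $r_1+r_2$.

Let $K_f$ be a compact open subgroup of the finite ad\`elic points of $H$ and put $\Gamma=H(F)\cap K_f$. By strong approximation and the decomposition of cuspidal cohomology \cite{BW},
the contribution of $\sigma$ to $H_\cusp^{r_1+r_2}(\Gamma,\CM)$ has dimension at least $\dim\sigma_f^{K_f}$. This is unbounded, because $\sigma_f$ is infinite dimensional.
This proves Theorem \ref{goal}.

Cuspidal cohomology injects into the cohomology of $\Gamma$, and restriction to a subgroup of finite index is injective.
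So the case $r_1=0$, $r_2=1$ gives Corollary \ref{betti}. \qed

\subsection{Algebras of higher degree}

\begin{proposition}
Let $D$ be a central simple algebra of degree $k\in\{3,4,5\}$ over a number field $F$. Then $SL(1,D)$ has an infinite dimensional cuspidal representation
with non-zero cohomology for trivial coefficients.
\end{proposition}

\begin{proof}
Choose $\tau_F$ as above. By \cite{GJ}, \cite{KS} and \cite{Ki}, $\mathrm{Sym}^{k-1}\tau_F$ is an isobaric automorphic representation of $GL(k,\AM_F)$.
At the finite places above $S$ it is a twist of the Steinberg representation, so it is cuspidal. At infinity it has the infinitesimal character of the trivial representation.
A real place can ramify in $D$ only if $k=4$, and there the component is induced from two discrete series.
By \cite{BR} it transfers to a cuspidal representation of $D^\times(\AM_F)$ with the same infinitesimal character.
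By \cite{LS2}, the restriction to $SL(1,D)$ has a cuspidal constituent $\sigma$. As $\sigma_\infty$ is unitary and has the infinitesimal character of the trivial representation,
it is cohomological \cite{SR}.
\end{proof}

For $k\ge6$ the same argument would need the automorphy of $\mathrm{Sym}^{k-1}\tau_F$, which is not proved here.

\begin{thebibliography}{BLS}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18 (2013).

\bibitem[BR]{BR} A. I. Badulescu, D. Renard, \emph{Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. 146 (2010).

\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).

\bibitem[BLS]{BLS} A. Borel, J.-P. Labesse, J. Schwermer, \emph{On the cuspidal cohomology of $S$-arithmetic subgroups of reductive groups over number fields}, Compos. Math. 102 (1996).

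\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).

\bibitem[Cl]{Cl} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups of $SL(2n)$ and the first Betti number of arithmetic $3$-manifolds}, Duke Math. J. 55 (1987).

\bibitem[CPS]{CPS} J. Cogdell, I. Piatetski-Shapiro, \emph{Converse theorems for $GL_n$}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Di]{Di} L. Dieulefait, \emph{Langlands base change for $GL(2)$}, Ann. of Math. 176 (2012).

\bibitem[FLS]{FLS} N. Freitas, B. V. Le Hung, S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).

\bibitem[GJ]{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ec. Norm. Sup. 11 (1978).

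\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, AMS, 1999.

\bibitem[JL]{JL} H. Jacquet, R. P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[JR]{JR} H. Jacquet, S. Rallis, \emph{On the Gross--Prasad conjecture for unitary groups}, Clay Math. Proc. 13, AMS, 2011.

\bibitem[Ki]{Ki} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[KS]{KS} H. Kim, F. Shahidi, \emph{Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$}, Ann. of Math. 155 (2002).

\bibitem[LS1]{LS1} J.-P. Labesse, J. Schwermer, \emph{On liftings and cusp cohomology of arithmetic groups}, Invent. Math. 83 (1986).

\bibitem[LS2]{LS2} J.-P. Labesse, J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019).

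\bibitem[La]{La} R. P. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1, AMS, 1979.

\bibitem[Mi]{Mi} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[Ra]{Ra} C. S. Rajan, \emph{On the non-vanishing of the first Betti number of hyperbolic three manifolds}, Math. Ann. 330 (2004).

\bibitem[SR]{SR} S. Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999).

\bibitem[Ta]{Ta} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem[Va]{Va} V. S. Varadarajan, \emph{Harmonic analysis on real reductive groups}, Lecture Notes in Math. 576, Springer, 1977.

\bibitem[Wa]{Wa} J. Wang, \emph{Strong Artin conjecture for generalized octahedral representations in $GL_3$}, arXiv:2609.38231.

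\bibitem[Z1]{Z1} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).

\bibitem[Z2]{Z2} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).

\end{thebibliography}
\end{document}
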